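# The quenched invariance principle under the sector condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the invariance principle for additive functionals of an ergodic Markov chain or process satisfying the sector condition holds from almost every starting point. No reversibility, rate of decay or extra moment is assumed. The proof writes the functional as a divergence, represents it by forward and backward martingales, and counts the scales at which a penalized corrector is large.

## 1. Introduction

Let $(X_n)_{n\ge0}$ be a Markov chain with transition operator $P$ and ergodic invariant probability $\pi$. This paper concerns the fluctuations of
$$S_n(f)=f(X_0)+\dots+f(X_{n-1}),\qquad f\in L^2(\pi),\tag{1}$$
when the chain starts at a fixed point. Put $\mathcal E(u,v)=\int(u-Pu)v\,d\pi$ and $\mathcal E(u)=\mathcal E(u,u)$. We assume that, for all $u,v\in L^2(\pi)$,
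$$|\mathcal E(u,v)|\le K\,\mathcal E(u)^{1/2}\mathcal E(v)^{1/2},\qquad \Big|\int fv\,d\pi\Big|\le C_f\,\mathcal E(v)^{1/2}.\tag{2}$$
The first inequality is the *sector condition*. The second says that $f\in H_{-1}$.

For a reversible chain the sector condition holds with $K=1$, and the invariance principle for (1) is due to Kipnis and Varadhan [12]. Varadhan [25] used the sector condition to treat a tagged particle in mean-zero asymmetric exclusion. It has since been a standard hypothesis of the nonreversible theory [13, 18]. These theorems hold on average, or in probability, with respect to the starting point. The *quenched* problem asks for a martingale $(M_n)$ with stationary increments such that, for $\pi$-almost every $x$ and for the chain started at $x$:

(i) $n^{-1/2}\max_{j\le n}|S_j(f)-M_j|\to0$ in probability;

(ii) $(n^{-1/2}S_{\lfloor ns\rfloor}(f))_{s\ge0}$ converges in law to a Brownian motion.

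For reversible chains the question goes back to [12, Remark 1.7]; see the survey [19]. The published criteria that we know require more than (2). Derriennic and Lin [5] assume $\|\sum_{j<n}P^jf\|_2=O(n^\alpha)$ with $\alpha<1/2$. Cuny and Merlevède [3] weaken this to $\sum_n n^{-3/2}\|\sum_{j<n}P^jf\|_2<\infty$, whereas (2) only gives $\|\sum_{j<n}P^jf\|_2=o(\sqrt n)$. Cuny and Peligrad [4] obtain a quenched central limit theorem for reversible chains under an additional iterated-logarithmic condition on the spectral measure of $f$. For nonreversible walks in random environments, Deuschel and Kösters [6] and Tóth [24] use ellipticity and the geometry of $\mathbb Z^d$. These tools are unavailable for a general chain.

Our main result, Theorem 1, states that (2) alone implies (i) and (ii). Theorem 2 is its continuous-time version. As a consequence, Varadhan's tagged particle converges to Brownian motion from almost every fixed initial configuration (Corollary 2). Proposition 2 shows that the sector condition cannot be replaced by the approximation property through which it enters the stationary theory. We do not treat the graded sector condition of [22].

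The hardest step concerns the solutions of the penalized equations
$$4^{-k}u_k+(I-P)u_k=f.$$
Put $F_k=2^{-k}u_k$. For reversible chains the spectral theorem gives $\sum_k\|F_k\|_2^2<\infty$. Without symmetry, this bound is one half of Kato's square root estimate, which sectorial forms need not satisfy [17]. We prove instead that, after a time change,
$$\sum_k\|F_k\|_p^p<\infty\quad\text{for some large }p=p(K).$$
This is Lemma 6. To prove it, we attach a potential to each scale at which $F_k$ is large, sort these potentials into layers, and show that averages of successive layers have small energy.

The scheme comes from the work of Matoussi and Stoica [16] on the obstacle problem for stochastic PDEs. They represent a divergence term by forward and backward martingales under the invariant measure, following [15, 23]. They then use convex combinations of penalized solutions to obtain uniform convergence along trajectories. Here the convex combinations must converge at a rate. We obtain one from the uniform convexity argument of Gurariĭ and Gurariĭ [9] and James [11]; a related estimate for Galerkin approximations is due to Feischl [8]. Forward–backward decompositions for nonreversible processes appear in [22, 27]. Time changes adapted to the energy density were used for random media in [1, 2].

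## 2. Preliminaries

The state space $\mathcal X$ is standard Borel, $P$ is a Markov kernel on it, and $\pi$ is an invariant probability. We write $(u,v)$ for the scalar product of $L^2(\pi)$, $\|\cdot\|_p$ for the norm of $L^p(\pi)$, and $P^*$ for the adjoint of $P$. The operator $P^*$ is positive and $P^*1=1$.

The chain started at $x$ has law $\mathbb P^x$, and $\mathbb P=\int\mathbb P^x\,\pi(dx)$. An event of full $\mathbb P$-probability has full $\mathbb P^x$-probability for almost every $x$. The letter $c$ denotes numerical constants, and $C$ denotes constants depending only on $K$.

### 2.1. Forward and backward representation of a divergence

Let $Q(dx\,dy)=\pi(dx)P(x,dy)$, and let $\|\cdot\|_Q$ be the norm of $L^2(Q)$. Put $\nabla v(x,y)=v(y)-v(x)$, so that $\|\nabla v\|_Q^2=2\mathcal E(v)$. For $\xi\in L^2(Q)$ define
$$\mathsf E_i\xi(z)=\mathbb E[\xi(X_0,X_1)\mid X_i=z]\quad(i=0,1),$$
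$$\operatorname{div}\xi=\mathsf E_0\xi-\mathsf E_1\xi,\qquad \Gamma(\xi)=\mathsf E_0(\xi^2)+\mathsf E_1(\xi^2).$$
Then $(\operatorname{div}\xi,v)=-\int\xi\,\nabla v\,dQ$. For $B\subset\mathcal X$, let $Q_B(\xi)$ be the integral of $\xi^2$ over $\{x\in B\text{ or }y\in B\}$. If $v$ vanishes outside $B$, the Cauchy–Schwarz inequality gives
$$|(\operatorname{div}\xi,v)|\le\big(2\,Q_B(\xi)\,\mathcal E(v)\big)^{1/2},\qquad Q_B(\xi)\le\int_B\Gamma(\xi)\,d\pi.\tag{3}$$

The space $H_{-1}$ consists of the $f\in L^2(\pi)$ for which
$$\|f\|_{-1}=\sup\{(f,v):\mathcal E(v)\le1\}<\infty.$$
Let $\mathcal G$ be the closure of $\{\nabla v:v\in L^2(\pi)\}$ in $L^2(Q)$. Its elements vanish on the diagonal. By the Riesz theorem, each $f\in H_{-1}$ equals $\operatorname{div}\xi$ for some $\xi\in\mathcal G$ with $\|\xi\|_Q=\|f\|_{-1}/\sqrt2$. In particular, $\|f\|_2\le2\|\xi\|_Q$.

**Lemma 1.** *For $f\in H_{-1}$ and $n\ge1$, we have $\mathbb E\max_{j\le n}S_j(f)^2\le cn\|f\|_{-1}^2$.*

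*Proof.* Take $\xi$ as above and write $\xi_j=\xi(X_{j-1},X_j)$. Then
$$S_n(f)=\sum_{j=1}^n\big(\xi_j-\mathsf E_1\xi(X_j)\big)-\sum_{j=1}^n\big(\xi_j-\mathsf E_0\xi(X_{j-1})\big)+\mathsf E_1\xi(X_n)-\mathsf E_1\xi(X_0).$$
Under $\mathbb P$, the terms of the second sum are martingale differences. Those of the first are backward martingale differences for the filtration $\sigma(X_i:i\ge j)$. Each term has variance at most $\|\xi\|_Q^2$.

Apply Doob's inequality to both sums, writing a partial sum of the first as the difference of two backward sums. Finally, $\mathbb E\max_{j\le n}(\mathsf E_1\xi(X_j))^2\le(n+1)\|\xi\|_Q^2$. ∎

### 2.2. Killed potentials

For $t\ge1$ put $\beta=t/(1+t)$ and
$$R_t=(t^{-1}+I-P)^{-1}=\sum_{n\ge0}\beta^{n+1}P^n.$$
Note that $R_t1=t$. For measurable sets $A\subset D$, the *potential of $A$ in $D$ at scale $t$* is
$$v=t^{-1/2}\sum_{n\ge0}\beta^{n+1}(\mathbf 1_DP^*)^n\mathbf 1_A.$$

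**Lemma 2.** *Let $\tau=\inf\{n:X_n\notin D\}$. The potential $v$ has the following properties.*

(a) $0\le v\le\sqrt t\,\mathbf 1_D$.

(b) *$\mathcal E(g,v)\le t^{-1/2}\int_Ag\,d\pi$ for every nonnegative $g\in L^2(\pi)$.*

(c) *If $f$ is bounded and $F=t^{-1/2}R_tf$, then*
$$(f,v)=\mathbb E\big[\mathbf 1_A(X_0)\big(F(X_0)-\beta^\tau F(X_\tau)\big)\big],$$
*where $\beta^\tau F(X_\tau)=0$ on $\{\tau=\infty\}$.*

*Proof.* Part (a) follows from $\sum_n\beta^{n+1}=t$. Next,
$$v=\beta t^{-1/2}\mathbf 1_A+\beta\mathbf 1_DP^*v,$$
so $(I-P^*)v\le t^{-1/2}\mathbf 1_A$. This gives (b). By duality,
$$(f,v)=t^{-1/2}\,\mathbb E\Big[\mathbf 1_A(X_0)\sum_{n<\tau}\beta^{n+1}f(X_n)\Big],$$
and the Markov property at $\tau$ gives (c). ∎

### 2.3. Hypotheses

To cover the position of a particle, we allow random increments. Let $(X_n,Y_n)$ take values in $\mathcal X\times\mathbb R^d$. Suppose that its conditional law given the past is a fixed kernel evaluated at $X_{n-1}$, with first marginal $P$. Put
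$$Z_n=Y_1+\dots+Y_n.$$
The choice $Y_n=f(X_{n-1})$ gives (1).

**Assumption (HE).** The only solutions of $Pu=u$ in $L^2(\pi)$ are the constants.

**Assumption (HS).** There is $K\ge1$ such that $|\mathcal E(u,v)|\le K\mathcal E(u)^{1/2}\mathcal E(v)^{1/2}$ for all $u,v\in L^2(\pi)$. Equivalently, $\|(I-P)u\|_{-1}\le K\mathcal E(u)^{1/2}$.

**Assumption (HD).** $\mathbb E|Y_1|^2<\infty$, and each coordinate of the drift $x\mapsto\mathbb E^xY_1$ belongs to $H_{-1}$.

### 2.4. Estimates along trajectories

**Lemma 3.** *Assume* (HS). *Let $g\in L^2(\pi)$, and let $\zeta$ be a random time independent of the chain. Then*
$$\mathbb E\max_{j\le\zeta}\big(g(X_j)-g(X_0)\big)^2\le C\,\mathbb E[\zeta]\,\mathcal E(g).$$

*Proof.* By conditioning, we may take $\zeta$ constant. The increment $g(X_j)-g(X_0)$ equals $-S_j((I-P)g)$ plus a martingale whose differences have variance at most $2\mathcal E(g)$. Use Lemma 1, (HS) and Doob's inequality. ∎

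**Lemma 4.** *Let $\xi\in L^2(Q)$, $u=R_t\operatorname{div}\xi$, $b\ge0$ and $g=(u-b)^+$. Then*
$$t^{-1}(u,g)+\tfrac12\mathcal E(g)\le Q_{\{u>b\}}(\xi).$$

*Proof.* On $\{g>0\}$ we have $u\wedge b=b\ge P(u\wedge b)$. Thus $\mathcal E(u\wedge b,g)\ge0$, which means $\mathcal E(u,g)\ge\mathcal E(g)$. Testing the equation for $u$ against $g$ and using (3), we get
$$t^{-1}(u,g)+\mathcal E(g)\le(\operatorname{div}\xi,g)\le Q_{\{u>b\}}(\xi)+\tfrac12\mathcal E(g).\qquad∎$$

**Corollary 1.** *Assume* (HS) *and $\Gamma(\xi)\le1$. Let $F=t^{-1/2}R_t\operatorname{div}\xi$, $b\ge0$ and $g=(F-b)^+$. Then*
$$(F,g)+\tfrac t2\,\mathcal E(g)\le\pi(F>b).\tag{4}$$
*For every independent random time $\zeta$ of mean $t$,*
$$\mathbb E\max_{j\le\zeta}g(X_j)^2\le C\pi(F>b).\tag{5}$$

*Proof.* Lemma 4 at level $b\sqrt t$ and (3) give (4). Since $\|g\|_2^2\le(F,g)$, Lemma 3 then gives (5). ∎

## 3. The invariance principle from almost every starting point

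### 3.1. The main results

**Theorem 1.** *Assume* (HE), (HS) *and* (HD). *There is $\chi\in L^2(Q;\mathbb R^d)$ such that*
$$M_n=\sum_{j=1}^n\big(Y_j+\chi(X_{j-1},X_j)\big)$$
*is a martingale and the following hold for $\pi$-almost every $x$.*

(i) *$n^{-1/2}\max_{j\le n}|Z_j-M_j|\to0$ in $\mathbb P^x$-probability.*

(ii) *Under $\mathbb P^x$, the process $(n^{-1/2}Z_{\lfloor ns\rfloor})_{s\ge0}$ converges in law in Skorokhod space to a Brownian motion with covariance $\mathbb E[M_1M_1^{\mathsf T}]$.*

For continuous time, let $\mathcal X$ be Polish and let $(X_s,Z_s)_{s\ge0}$ be a càdlàg Markov additive process. This means that $Z_0=0$ and that, given the past up to time $s$, the process $(X_{s+\cdot},Z_{s+\cdot}-Z_s)$ has law $\mathbb P^{X_s}$. Let $\pi$ be an ergodic invariant probability for $X$. Denote the semigroup by $(P_s)$ and its generator on $L^2(\pi)$ by $L$. Put $\mathcal D(v)=(-Lv,v)$.

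**Theorem 2.** *Suppose that $\mathbb E\sup_{s\le1}|Z_s|^2<\infty$ and that $\mathbb E^xZ_s=\int_0^sP_rf(x)\,dr$, with $f\in L^2(\pi;\mathbb R^d)$. Suppose also that there are constants $K\ge1$ and $C_f$ such that*
$$|(Lu,v)|\le K\mathcal D(u)^{1/2}\mathcal D(v)^{1/2},\qquad |(f_i,v)|\le C_f\mathcal D(v)^{1/2}\tag{6}$$
*for all $u,v$ in the domain of $L$ and all $i\le d$. Then, for $\pi$-almost every $x$, the process $(\varepsilon Z_{s/\varepsilon^2})_{s\ge0}$ converges in law under $\mathbb P^x$, as $\varepsilon\to0$, to a Brownian motion whose covariance does not depend on $x$.*

The choice $Z_s=\int_0^sf(X_r)\,dr$ is allowed. Integrating over $x$ shows that the covariance is that of the stationary invariance principle.

Now let $\mathsf p$ be a finitely supported probability on $\mathbb Z^d\setminus\{0\}$ with mean zero, whose support generates $\mathbb Z^d$. We exclude the one-dimensional nearest-neighbor case. Consider the exclusion process with jump law $\mathsf p$ and a tagged particle initially at the origin. Let $\mu_\rho$ be the Bernoulli measure of density $\rho\in(0,1)$ on $\{0,1\}^{\mathbb Z^d\setminus\{0\}}$.

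**Corollary 2.** *For $\mu_\rho$-almost every initial configuration, the diffusively rescaled position of the tagged particle converges in law to a Brownian motion. Its covariance is the equilibrium self-diffusion matrix.*

*Proof.* We use three known facts about the configuration seen from the tagged particle [21, 25], [13, Chapter 6].

- The measure $\mu_\rho$ is invariant and ergodic.
- The generator satisfies the first inequality in (6).
- The drift $f(\eta)=\sum_zz\,\mathsf p(z)(1-\eta(z))$ satisfies the second.

The inequalities extend from local functions, which form a core, to the domain of $L$. The particle makes bounded jumps at bounded rates, so the moment condition holds. Theorem 2 applies. ∎

### 3.2. Penalization with bounded energy density

Throughout this subsection we assume (HS) and take $f=\operatorname{div}\xi$ with $\Gamma(\xi)\le1$. In particular, $|f|\le2$. For $k\ge0$ put
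$$t_k=4^k,\qquad u_k=R_{t_k}f,\qquad F_k=t_k^{-1/2}u_k.$$
Define $\delta\in(0,1)$ by
$$2^{1-\delta}=2-\frac1{5K^2}.\tag{7}$$

**Lemma 5.** *Let $\Lambda\ge4$. Let $\mathcal I$ be a finite set of indices such that $t_l\ge\Lambda t_k$ whenever $k<l$ belong to $\mathcal I$. Put $\nu(a)=\sum_{k\in\mathcal I}\pi(F_k>a)$. For $0<a\le1$ and every power $J$ of $2$,*
$$\nu(a)\le Ca^{-2}J^{1-\delta}+C\big(a^{-2}J^{-\delta}+a^{-3/2}\Lambda^{-1/4}\big)\nu(a/4).\tag{8}$$

*Proof.* All indices $k,l$ below belong to $\mathcal I$. Put
$$A_k=\{F_k>a\},\qquad m_k=\pi(F_k>a/4),\qquad \nu'=\nu(a/4)=\sum_km_k.$$
Let $\zeta_k$ be independent of the chain, with $\mathbb P(\zeta_k\ge n)=\beta_k^n$ and $\beta_k=t_k/(1+t_k)$. Its mean is $t_k$.

*Step 1: choice of a threshold.* For $\alpha\in[a/4,a/2]$ let $D_k=\{F_k>\alpha\}$, which contains $A_k$. Let $B_k$ be the event that $X_0\in A_k$ and that, for some $l>k$, the sequence $(\mathbf 1_{D_l}(X_n))_{n\le\zeta_k}$ is not constant.

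Fix $l>k$ and put $g_l=(F_l-a/4)^+$. The set of $\alpha$ for which this sequence is not constant has Lebesgue measure at most
$$2\max_{n\le\zeta_k}|g_l(X_n)-g_l(X_0)|.$$
By Lemma 3 and (4), the second moment of this variable is at most $C(t_k/t_l)m_l$. Averaging over $\alpha$ and using the Cauchy–Schwarz inequality gives
$$\frac4a\int_{a/4}^{a/2}\sum_k\mathbb P(B_k)\,d\alpha\le\frac Ca\sum_{k<l}\Big(\frac{t_k}{t_l}\Big)^{1/2}(m_km_l)^{1/2}\le\frac{C\nu'}{a\sqrt\Lambda}.$$
We may therefore fix $\alpha$ so that
$$\sum_k\mathbb P(B_k)\le Ca^{-1}\Lambda^{-1/2}\nu'.\tag{9}$$

*Step 2: the layers.* Define
$$N=\sum_l\mathbf 1_{D_l},\qquad N_k=\sum_{l\ge k}\mathbf 1_{D_l},$$
and, for $j\ge1$,
$$D_k^j=D_k\cap\{N_k=j\},\qquad A_k^j=A_k\cap D_k^j.$$
Thus $x\in D_k^j$ means that $k$ is the $j$th largest index with $x\in D_k$. Let $v_k^j$ be the potential of $A_k^j$ in $D_k^j$ at scale $t_k$, and put
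$$v^j=\sum_kv_k^j,\qquad w_j=\sum_k\pi(A_k^j).$$
Only finitely many $v^j$ are nonzero, and $\sum_jw_j=\nu(a)$.

Let $x\in A_k^j$. It belongs to no other set $D_l^j$, so $v^j(x)\le\sqrt{t_k}$ by Lemma 2(a). If $x\in D_l^i$ with $i>j$, then $l<k$, and $l$ determines $i$. Hence
$$\sum_{i>j}v^i(x)\le\sum_{l<k}\sqrt{t_l}\le\sqrt{t_k}.$$
Lemma 2(b), summed over $k$, now gives
$$\mathcal E(v^j)\le w_j,\qquad \mathcal E(v^i+\dots+v^{i'},v^j)\le w_j\quad\text{for }j<i\le i'.\tag{10}$$

*Step 3: a lower bound.* Suppose that $X_0\in A_k^j$, and let $\tau$ be the exit time from $D_k^j$. Then $F_k(X_0)>a$ and
$$\beta_k^\tau F_k(X_\tau)\le a/2+\beta_k^\tau\big(F_k(X_\tau)-a/2\big)^+.$$
If $F_k(X_\tau)>a/2$, then $X_\tau\in D_k$. The exit must therefore result from a change in $\mathbf 1_{D_l}$ for some $l>k$. If also $\tau\le\zeta_k$, the event $B_k$ occurs.

Given the chain, the probability that $\tau\le\zeta_k$ is $\beta_k^\tau$. Lemma 2(c), summed over $j$, thus yields
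$$\sum_j(f,v_k^j)\ge\frac a2\pi(A_k)-\mathbb E\Big[\mathbf 1_{B_k}\max_{n\le\zeta_k}\big(F_k(X_n)-a/2\big)^+\Big].$$
By (5), the maximum has second moment at most $Cm_k$. Summing over $k$ and using the Cauchy–Schwarz inequality and (9), we obtain
$$\sum_j(f,v^j)\ge\frac a2\nu(a)-Ca^{-1/2}\Lambda^{-1/4}\nu'.\tag{11}$$

*Step 4: an upper bound.* For $b=0,1,\dots$ put $V_b=v^{bJ+1}+\dots+v^{bJ+J}$. By (10) and Lemma 8 of Section 4,
$$\sum_b\mathcal E(V_b)\le\tfrac52J^{1-\delta}\nu(a).$$
The function $V_b$ vanishes outside $\{N>bJ\}$, and
$$\sum_b\pi(N>bJ)\le1+\frac1J\int N\,d\pi\le1+\frac{\nu'}J.$$
Apply (3) to each $V_b$, and then the Cauchy–Schwarz inequality in $b$:
$$\sum_j(f,v^j)\le\Big[5J^{1-\delta}\nu(a)\Big(1+\frac{\nu'}J\Big)\Big]^{1/2}\le\frac a4\nu(a)+\frac5aJ^{1-\delta}\Big(1+\frac{\nu'}J\Big).$$
Together with (11), this proves (8). ∎

**Lemma 6 (Summability over the scales).** *With $p=2+2/\delta$,*
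$$\sum_{k\ge0}\|F_k\|_p^p\le C.$$

*Proof.* Fix $k_0$ and now put $\nu(a)=\sum_{k\le k_0}\pi(F_k>a)$. Let $q=p-1$ and $\kappa=4^{-q}/2$.

Given $a\in(0,1]$, choose $J$ and $\Lambda=4^r$, with $r$ a positive integer, so that the coefficient of $\nu(a/4)$ in (8) is at most $\kappa$. This can be done with
$$J\le Ca^{-2/\delta},\qquad r\le C\big(1+\log(1/a)\big)\le C/a.$$
Apply Lemma 5 to each residue class modulo $r$ and add the results:
$$\nu(a)\le Ca^{-q}+\kappa\,\nu(a/4).$$
The number $H=\sup_{0<a\le1}a^q\nu(a)$ is at most $k_0+1$, and the last inequality gives $H\le C+H/2$. Thus $\nu(a)\le Ca^{-q}$ on $(0,1]$, uniformly in $k_0$.

For an integer $m\ge1$, (4) with $b=m$ gives $(m+1)\pi(F_k>m+1)\le\pi(F_k>m)$. Hence $\nu(m)\le C/m!$. It follows that
$$\sum_{k\le k_0}\|F_k^+\|_p^p=\int_0^\infty pa^{p-1}\nu(a)\,da\le C.$$
Let $k_0\to\infty$, and apply the same argument to $-f$. ∎

**Lemma 7.** *For $\pi$-almost every $x$,*
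$$\limsup_{n\to\infty}\frac1n\,\mathbb E^x\max_{j\le n}S_j(f)^2\le c.$$

*Proof.* It is enough to consider $n=t_k$. Write $t=t_k$ and $u=u_k$. The equation for $u$ gives
$$S_j(f)=M_j^u+u(X_0)-u(X_j)+t^{-1}S_j(u),\qquad M_j^u=\sum_{i=1}^j\big(u(X_i)-Pu(X_{i-1})\big).$$
Therefore
$$\max_{j\le t}|S_j(f)-M_j^u|\le3\sqrt t\,\max_{j\le t}|F_k(X_j)|.\tag{12}$$
By (5), applied to $\pm f$, and Lemma 6,
$$\sum_k\mathbb E\max_{j\le t_k}\big((|F_k(X_j)|-1)^+\big)^2\le C\sum_k\pi(|F_k|>1)<\infty.$$
The same series with $\mathbb E^x$ in place of $\mathbb E$ then converges for almost every $x$. For such $x$,
$$\limsup_k\mathbb E^x\max_{j\le t_k}F_k(X_j)^2\le2.\tag{13}$$

It remains to bound the martingale. Let $\gamma=\mathsf E_0((\nabla u)^2)$, which is bounded. Since $\beta^t\ge e^{-1}$, Doob's inequality gives
$$\mathbb E^x\max_{j\le t}(M_j^u)^2\le4\sum_{j<t}P^j\gamma(x)\le4e\,R_t\gamma(x).\tag{14}$$
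Expanding $\gamma$ and using the equation for $u$, we find
$$\gamma=P(u^2)-2uPu+u^2=-(t^{-1}+I-P)(u^2)-t^{-1}u^2+2uf.$$
Thus $R_t\gamma\le2R_t(uf)$.

The product $uf$ is a divergence up to a controlled error. Indeed, for $\theta(x,y)=u(y)\xi(x,y)$ we have
$$uf=\operatorname{div}\theta-\mathsf E_0(\xi\nabla u),\qquad |\mathsf E_0(\xi\nabla u)|\le\sqrt\gamma\le1+\gamma/4.$$
Put $G_k=t^{-1}R_t\operatorname{div}\theta$. Then $R_t\gamma\le2tG_k+2t+\frac12R_t\gamma$, so
$$R_t\gamma\le4t(1+G_k).$$
Lemma 9 of Section 4 and Lemma 6 show that
$$\sum_k\pi(G_k>1)\le C\sum_k\|F_k\|_p^p<\infty.$$
By the Borel–Cantelli lemma, for almost every $x$ we have $R_t\gamma(x)\le8t$ for all large $k$. Combine this with (12)–(14). ∎

### 3.3. Time change and proof of the theorems

We now remove the bound on $\Gamma(\xi)$ by slowing the chain where $\Gamma(\xi)$ is large. This preserves the sector constant.

**Proposition 1.** *Assume* (HE) *and* (HS), *and let $f\in H_{-1}$. For $\pi$-almost every $x$ and every $\lambda>0$,*
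$$\limsup_{n\to\infty}\mathbb P^x\Big(\max_{j\le n}|S_j(f)|>\lambda\sqrt n\Big)\le c\lambda^{-2}\|f\|_{-1}^2.$$

*Proof.* By homogeneity, assume that $f=\operatorname{div}\xi$ with $\xi\in\mathcal G$ and $\|\xi\|_Q=1$. Take a finite version of $W=1+\Gamma(\xi)$. Its integral is $3$. Define
$$\widetilde P=I+W^{-1}(P-I),\qquad \widetilde\pi=\tfrac13W\pi.$$
The kernel $\widetilde P$ preserves $\widetilde\pi$. Its form is $\mathcal E/3$ on $L^2(\widetilde\pi)\subset L^2(\pi)$, so it satisfies (HS) with the same $K$.

Off the diagonal we have $\widetilde Q=Q/3$, and $\xi$ vanishes on the diagonal. Hence
$$\widetilde{\operatorname{div}}\,\xi=f/W,\qquad \widetilde\Gamma(\xi)=\Gamma(\xi)/W\le1.$$
Lemma 7 therefore applies to the sums $\widetilde S_i=\sum_{l<i}(f/W)(\widetilde X_l)$ of the $\widetilde P$-chain.

Construct that chain from $X$ as follows. Given $X$, let $T_j$ be independent geometric variables on $\{1,2,\dots\}$ with means $W(X_j)$. The chain $\widetilde X$ spends $T_j$ steps at $X_j$. Put $\sigma_n=T_0+\dots+T_{n-1}$. The sequence $(X_j,T_j)$ is stationary and ergodic under $\mathbb P$, so $\sigma_n/n\to3$ almost surely. Moreover,
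$$\Theta_n:=\widetilde S_{\sigma_n}-S_n(f)=\sum_{j<n}f(X_j)\Big(\frac{T_j}{W(X_j)}-1\Big).$$
Given $X$, the summands are independent and centered, with variances at most $f(X_j)^2$. By Doob's inequality and Lemma 10(a) of the Appendix, for almost every $x$,
$$\limsup_n\frac1n\,\mathbb E^x\max_{j\le n}\Theta_j^2\le4\|f\|_2^2\le16.$$
The probability in the statement is at most
$$\mathbb P^x(\sigma_n>4n)+\frac4{\lambda^2n}\Big(\mathbb E^x\max_{i\le4n}\widetilde S_i^2+\mathbb E^x\max_{j\le n}\Theta_j^2\Big).$$
Since $\pi$ and $\widetilde\pi$ are equivalent, the result follows. ∎

*Proof of Theorem 1.* To construct $\chi$ and prove (i), we may work with one coordinate. Put $f(x)=\mathbb E^xY_1$.

By (HS), the map $(\nabla u,\nabla v)\mapsto\mathcal E(u,v)$ extends to a bounded coercive bilinear form $\mathfrak a$ on $\mathcal G$. By (HD) and the Lax–Milgram theorem, there is $\chi\in\mathcal G$ such that $\mathfrak a(\chi,\nabla v)=(f,v)$ for all $v\in L^2(\pi)$.

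Choose $h_m\in L^2(\pi)$ such that $\psi_m=\chi-\nabla h_m\to0$ in $L^2(Q)$. Put $f_m=f-(I-P)h_m$. Then $(f_m,v)=\mathfrak a(\psi_m,\nabla v)$, so
$$\|f_m\|_{-1}\le K\|\psi_m\|_Q\to0.$$
In particular, $f_m\to0$ in $L^2(\pi)$. Consequently $\mathsf E_0\chi=\lim_m(P-I)h_m=-f$, and $M$ is a martingale.

Since $\mathsf E_0\psi_m=-f_m$, we have
$$M_n-Z_n=h_m(X_n)-h_m(X_0)+\sum_{j=1}^n\big(\psi_m(X_{j-1},X_j)-\mathsf E_0\psi_m(X_{j-1})\big)-S_n(f_m).$$
Fix $m$ and consider the three contributions.

- As $h_m\in L^2(\pi)$, the Borel–Cantelli lemma gives $\max_{j\le n}|h_m(X_j)|=o(\sqrt n)$ almost surely.
- The sum is a martingale. By Doob's inequality and Lemma 10(a), the $\mathbb P^x$-second moment of its maximum is at most $(4\|\psi_m\|_Q^2+o(1))n$, for almost every $x$.
- Proposition 1 applies to $S_n(f_m)$.

Outside a single null set of starting points, we obtain, for all $m$ and $\lambda>0$,
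$$\limsup_n\mathbb P^x\Big(\max_{j\le n}|Z_j-M_j|>\lambda\sqrt n\Big)\le c\lambda^{-2}\big(\|\psi_m\|_Q^2+\|f_m\|_{-1}^2\big).$$
Letting $m\to\infty$ proves (i).

For (ii), put $\Delta_j=M_j-M_{j-1}$. The conditional covariance of $\Delta_j$ is a fixed integrable function of $X_{j-1}$. So is the conditional expectation of $|\Delta_j|^2\mathbf 1_{\{|\Delta_j|>b\}}$, for each integer $b$. Birkhoff's theorem, followed by $b\to\infty$, verifies both conditions of Lemma 10(b) under $\mathbb P^x$, for almost every $x$. The invariance principle holds for $M$, and (i) transfers it to $Z$. ∎

*Proof of Theorem 2.* Let $0=s_0<s_1<\cdots$ be the times of an independent Poisson process of rate one. The sampled chain $(X_{s_n})$ has transition operator $P=(I-L)^{-1}$, which satisfies (HE).

Every $g,g'\in L^2(\pi)$ can be written as $g=(I-L)v$ and $g'=(I-L)v'$. Then
$$\mathcal E(g,g')=(-Lv,v')+(Lv,Lv'),\qquad \mathcal E(g)=\mathcal D(v)+\|Lv\|_2^2.$$
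Thus (6) implies (HS). It also gives
$$|(f_i,g)|\le C_f\mathcal D(v)^{1/2}+\|f_i\|_2\|Lv\|_2,$$
so $f_i\in H_{-1}$. The increments $Y_n=Z_{s_n}-Z_{s_{n-1}}$ have drift $Pf=f-(I-P)f$, whose coordinates belong to $H_{-1}$ by (HS).

By stationarity and the triangle inequality,
$$\mathbb E\sup_{r\le s}|Z_r|^2\le(s+1)^2\,\mathbb E\sup_{r\le1}|Z_r|^2.$$
Hence the identically distributed variables $O_n=\sup_{s_{n-1}\le s\le s_n}|Z_s-Z_{s_{n-1}}|$ are square integrable. This completes the verification of (HD), so Theorem 1 applies to $(Z_{s_n})$.

Almost surely, $\max_{j\le n}O_j=o(\sqrt n)$ and $s_n/n\to1$. Since the limit has continuous paths, a random change of time gives the assertion. ∎

### 3.4. The role of the sector constant

The stationary invariance principle only needs $f$ to be an $H_{-1}$-limit of functions $(I-P)h$. This follows from Lemma 1 and the decomposition in the proof of Theorem 1. The next example shows that this property is insufficient for a fixed starting point. Other failures of quenched convergence are given in [4, 26].

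**Proposition 2.** *There is an ergodic product of irreducible finite chains, and a bounded $H_{-1}$-limit $f$ of functions $(I-P)h$, with the following properties. Under $\mathbb P$, the variables $f(X_j)$ are centered and i.i.d. For almost every $x$, the laws of $S_n(f)/\sqrt n$ under $\mathbb P^x$ are not tight.*

*Proof.* Give $\mathcal X=\prod_{m\ge1}\{-1,1\}^{n_m}$ the uniform product measure. At each step, delete the first sign of every block and append an independent fair sign. The stationary chain is a factor of an i.i.d. sequence, so it is ergodic. Let
$$f(x)=\sum_m2^{-m}x_1^m.$$
The variables $f(X_j)$ are centered and i.i.d. under $\mathbb P$.

The tail $f_m=\sum_{i>m}2^{-i}x_1^i$ is the divergence of $\xi(x,y)=f_m(x)$, since $\mathsf E_1\xi=0$. Thus $\|f_m\|_{-1}\to0$. Also $f-f_m=(I-P)h$ with $h=\sum_{i\le m}2^{-i}\sum_jx_j^i$.

Write $s_n^m=x_1^m+\dots+x_n^m$. Under $\mathbb P^x$, the sum $S_n(f)$ has variance at most $n$ and mean
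$$\mathsf m_n(x)=\sum_m2^{-m}s^m_{n\wedge n_m}.$$
By the law of the iterated logarithm, we can choose $n_m$ so that, with probability at least $1/2$, some $n\in[m,n_m]$ satisfies $2^{-m}s_n^m\ge m\sqrt n$. Condition on block $m$ and take the first such $n$. The remaining terms of $\mathsf m_n$ have a symmetric sum. Therefore
$$\pi\big(\mathsf m_n\ge m\sqrt n\text{ for some }n\ge m\big)\ge\tfrac14\quad\text{for every }m.$$
So $\limsup_n\mathsf m_n/\sqrt n=\infty$ with positive probability. Each block contributes a bounded amount to $\mathsf m_n$, so this is a tail event and has probability one. Since the variance is at most $n$, tightness fails. ∎

## 4. Two auxiliary lemmas

The first lemma is the quantitative statement about convex combinations used in Lemma 5.

**Lemma 8.** *Assume* (HS), *and let $J$ be a power of $2$. Suppose that $v^1,\dots,v^J\in L^2(\pi)$ and $w_1,\dots,w_J\ge0$ satisfy* (10). *With $\delta$ defined by* (7),
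$$\mathcal E(v^1+\dots+v^J)\le\tfrac52J^{1-\delta}(w_1+\dots+w_J).$$

*Proof.* Put $r=2-1/(5K^2)\ge9/5$. We prove by induction that the estimate holds for $J=2^m$ with the constant $\kappa_m=\frac52r^m-\frac32$. For $m=0$ it is the first inequality in (10).

For $J=2^{m+1}$, let $U$ and $V$ be the sums over the first and second halves. Let $w$ be the sum of all the $w_j$. By (10), $\mathcal E(V,U)\le w$. Hence
$$\mathcal E(U)=\mathcal E(U-V,U)+\mathcal E(V,U)\le K\mathcal E(U-V)^{1/2}\mathcal E(U)^{1/2}+w,$$
which gives $\mathcal E(U)\le K^2\mathcal E(U-V)+2w$. Since $\mathcal E(V)\le2\mathcal E(U)+2\mathcal E(U-V)$, we obtain
$$\mathcal E(U)+\mathcal E(V)\le5K^2\mathcal E(U-V)+6w.$$
The parallelogram identity and the induction hypothesis now yield
$$\mathcal E(U+V)\le r\big(\mathcal E(U)+\mathcal E(V)\big)+\tfrac65w\le\big(r\kappa_m+\tfrac65\big)w\le\kappa_{m+1}w.$$
The last step uses $r\ge9/5$. Finally, $r^m=(2^m)^{1-\delta}$. ∎

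**Lemma 9.** *Let $\Gamma(\xi)\le1$, $t\ge1$ and $p>2$, and let $F$ be bounded. Put*
$$\theta(x,y)=\sqrt t\,F(y)\xi(x,y),\qquad G=t^{-1}R_t\operatorname{div}\theta.$$
*Then $\pi(G>1)\le c_p\|F\|_p^p$, where $c_p$ depends only on $p$.*

*Proof.* Let $b,\varepsilon>0$. Apply Lemma 4 to $\theta$ at level $tb$, and split the right side according to whether $|F(y)|\le\varepsilon$. Using $\Gamma(\xi)\le1$, we get
$$2b^2\pi(G>2b)\le\big(G,(G-b)^+\big)\le t^{-1}Q_{\{G>b\}}(\theta)\le\varepsilon^2\pi(G>b)+\varepsilon^{2-p}\|F\|_p^p.$$
The choice $\varepsilon=2^{-p/2}b$ gives
$$(2b)^p\pi(G>2b)\le\tfrac12b^p\pi(G>b)+c_p'\|F\|_p^p.$$
The number $H=\sup_{0<b\le1}b^p\pi(G>b)$ is finite. Taking the supremum over $b\le1/2$ gives $H\le H/2+c_p'\|F\|_p^p$, which proves the lemma. ∎

## Appendix

We record two classical results in the form used above: Hopf's ergodic theorem [14] and the martingale invariance principle [7, Chapter 7], [10].

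**Lemma 10.** (a) *Under* (HE), *for $g\in L^1(\pi)$, we have $n^{-1}\sum_{j<n}P^jg\to\int g\,d\pi$ almost everywhere.*

(b) *Let $(\Delta_j)$ be square-integrable $\mathbb R^d$-valued martingale differences for a filtration $(\mathcal F_j)$. Suppose that, in probability,*
$$\frac1n\sum_{j\le n}\mathbb E[\Delta_j\Delta_j^{\mathsf T}\mid\mathcal F_{j-1}]\to\Sigma,\qquad \frac1n\sum_{j\le n}\mathbb E\big[|\Delta_j|^2\mathbf 1_{\{|\Delta_j|>\varepsilon\sqrt n\}}\mid\mathcal F_{j-1}\big]\to0$$
*for a deterministic matrix $\Sigma$ and every $\varepsilon>0$. Then $(n^{-1/2}\sum_{j\le ns}\Delta_j)_{s\ge0}$ converges in law to a Brownian motion with covariance $\Sigma$.*

See also [20] for the formulation of quenched limit theorems for stationary Markov chains.

## References

[1] Ba, M. and Mathieu, P. (2015). A Sobolev inequality and the individual invariance principle for diffusions in a periodic potential. *SIAM J. Math. Anal.* 47.

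[2] Biskup, M., Chen, X., Kumagai, T. and Wang, J. (2021). Quenched invariance principle for a class of random conductance models with long-range jumps. *Probab. Theory Related Fields* 180.

[3] Cuny, C. and Merlevède, F. (2014). On martingale approximations and the quenched weak invariance principle. *Ann. Probab.* 42.

[4] Cuny, C. and Peligrad, M. (2012). Central limit theorem started at a point for stationary processes and additive functionals of reversible Markov chains. *J. Theoret. Probab.* 25.

[5] Derriennic, Y. and Lin, M. (2003). The central limit theorem for Markov chains started at a point. *Probab. Theory Related Fields* 125.

[6] Deuschel, J.-D. and Kösters, H. (2008). The quenched invariance principle for random walks in random environments admitting a bounded cycle representation. *Ann. Inst. H. Poincaré Probab. Statist.* 44.

[7] Ethier, S. N. and Kurtz, T. G. (1986). *Markov Processes: Characterization and Convergence.* Wiley.

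[8] Feischl, M. (2022). Inf-sup stability implies quasi-orthogonality. *Math. Comp.* 91.

[9] Gurariĭ, V. I. and Gurariĭ, N. I. (1971). Bases in uniformly convex and uniformly smooth Banach spaces. *Izv. Akad. Nauk SSSR Ser. Mat.* 35.

[10] Helland, I. S. (1982). Central limit theorems for martingales with discrete or continuous time. *Scand. J. Statist.* 9.

[11] James, R. C. (1972). Super-reflexive spaces with bases. *Pacific J. Math.* 41.

[12] Kipnis, C. and Varadhan, S. R. S. (1986). Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. *Comm. Math. Phys.* 104.

[13] Komorowski, T., Landim, C. and Olla, S. (2012). *Fluctuations in Markov Processes.* Springer.

[14] Krengel, U. (1985). *Ergodic Theorems.* de Gruyter.

[15] Lyons, T. J. and Zheng, W. A. (1988). A crossing estimate for the canonical process on a Dirichlet space and a tightness result. *Astérisque* 157–158.

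[16] Matoussi, A. and Stoica, L. (2010). The obstacle problem for quasilinear stochastic PDE's. *Ann. Probab.* 38.

[17] McIntosh, A. (1972). On the comparability of $A^{1/2}$ and $A^{*1/2}$. *Proc. Amer. Math. Soc.* 32.

[18] Osada, H. and Saitoh, T. (1995). An invariance principle for non-symmetric Markov processes and reflecting diffusions in random domains. *Probab. Theory Related Fields* 101.

[19] Peligrad, M. (2013). Quenched invariance principles via martingale approximation. arXiv:1304.4580.

[20] Peligrad, M. (2022). On the quenched CLT for stationary Markov chains. arXiv:2209.03146.

[21] Saada, E. (1987). A limit theorem for the position of a tagged particle in a simple exclusion process. *Ann. Probab.* 15.

[22] Sethuraman, S., Varadhan, S. R. S. and Yau, H.-T. (2000). Diffusive limit of a tagged particle in asymmetric simple exclusion processes. *Comm. Pure Appl. Math.* 53.

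[23] Stoica, I. L. (2003). A probabilistic interpretation of the divergence and BSDE's. *Stochastic Process. Appl.* 103.

[24] Tóth, B. (2018). Quenched central limit theorem for random walks in doubly stochastic random environment. *Ann. Probab.* 46.

[25] Varadhan, S. R. S. (1995). Self diffusion of a tagged particle in equilibrium for asymmetric mean zero random walk with simple exclusion. *Ann. Inst. H. Poincaré Probab. Statist.* 31.

[26] Volný, D. and Woodroofe, M. (2010). An example of non-quenched convergence in the conditional central limit theorem for partial sums of a linear process. In *Dependence in Probability, Analysis and Number Theory.* Kendrick Press.

[27] Wu, L. (1999). Forward-backward martingale decomposition and compactness results for additive functionals of stationary ergodic Markov processes. *Ann. Inst. H. Poincaré Probab. Statist.* 35.
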